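\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}

\newtheorem{thm}{Theorem}
\newtheorem{question}{Question}
\newtheorem{lem}{Lemma}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{example}[lem]{Example}

\newcommand{\ch}{\mathrm{CH}}
\newcommand{\Md}{(\mathrm M_d)}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\eps}{\varepsilon}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\Q}{\mathcal Q}

\title{A strong measuring principle forced without new reals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A strong form $\Md$ of Moore's principle Measuring is forced over an arbitrary model of $\ch$, by an $\aleph_2$-cc forcing that adds no $\omega$-sequences of ordinals. The principle says: \emph{given a dense family of subsets of each countable limit ordinal, some club is eventually inside a member of the given family at each of its limit points}. In particular, Measuring does not imply that there is a nonconstructible real. The iteration is chosen as a branch of a much longer tree of iterations whose generic clubs are nested inside one another. Limit stages are passed by making this tree existentially closed.
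\end{abstract}

\section{Introduction}

Many consequences of the Proper Forcing Axiom are consistent with the Continuum Hypothesis ($\ch$). Most proofs of this kind use Shelah's theory of iterations that add no reals \citep{PIF,NNR}. The theory has real limits. There are two $\Pi_2$ sentences, each forceable with $\ch$ from large cardinals, whose conjunction refutes $\ch$ \citep{ALM}. The forcing axiom for completely proper forcings refutes $\ch$ as well \citep{Moore13}.

A standard test of these limits is Moore's principle \emph{Measuring} \citep{EMM}. It says that if $C_\delta$ is a closed subset of $\delta$ for each $\delta<\omega_1$, then there is a club $E$ such that, at every limit point $\delta$ of $E$, a tail of $E\cap\delta$ is contained in $C_\delta$ or disjoint from it. One instance can be forced without adding reals. \citet{AM} published a construction of a model of Measuring with $\ch$, in which $2^{\aleph_1}$ is a prescribed regular cardinal. Their forcing adds Cohen reals, and they record the following question of Moore.

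\begin{question}\label{q}
Does Measuring imply that there is a nonconstructible real?
\end{question}

A negative answer is announced in the preprint of \citet{GS}. As reported by \citet{AM}, it rests on the assertion that countable support iterations of the natural measuring posets add no reals. We know of no published version of that preprint and have not verified its argument. Nothing below depends on either paper.

We force a more general principle. Let $\delta$ be a countable limit ordinal. A \emph{club base} on $\delta$ is a countable downwards directed family $\D$ of clubs of $\delta$ such that every tail of $\delta$ includes a member of $\D$. A set is \emph{$\D$-stationary} if it meets every member of $\D$. A family $\K$ of subsets of $\delta$ is \emph{dense} if, for every club base $\D$ and every $\D$-stationary open $O$, there are a $\D$-stationary open $O'\subseteq O$, a set $D\in\D$ and a set $K\in\K$ with $O'\cap D\subseteq K$.

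\begin{itemize}
\item[$\Md$] Let $\K_\delta$ be a dense family on $\delta$ for each limit $\delta<\omega_1$. Then there is a club $E\subseteq\omega_1$ such that, at every limit point $\delta$ of $E$, a tail of $E\cap\delta$ is contained in a member of $\K_\delta$.
\end{itemize}

\begin{thm}[$\ch$]\label{main}
There is an $\aleph_2$-cc forcing of size at most $2^{\aleph_1}$ that adds no $\omega$-sequences of ordinals and forces $\Md$.
\end{thm}

This forcing preserves the reals, all cofinalities and the continuum function. Apply it over $L$, or over an extension of $L$ by Cohen subsets of $\omega_1$. Then Measuring holds and every real is constructible, which answers question~\ref{q}. Moreover $2^{\aleph_1}$ can be any cardinal of cofinality above $\omega_1$, singular or not. The theorem goes beyond the two statements quoted above both in this respect and in the principle forced, which allows continuum many alternatives at each $\delta$.

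\begin{example}\label{ex-meas}
If $C\subseteq\delta$ is closed then $\{C,\delta\setminus C\}$ is dense. Indeed, either $O\setminus C$ is $\D$-stationary, or $O\cap D\subseteq C$ for some $D\in\D$. Thus $\Md$ implies Measuring.
\end{example}

\begin{example}
Let $f_\delta:\delta\to\omega$ be continuous, and let $\mathcal J_\delta$ be a tall ideal on $\omega$ containing the finite sets. Then $\{f_\delta^{-1}[a]:a\in\mathcal J_\delta\}$ is dense. To see this, pick $\nu_k\in O\cap D_k$ along a decreasing sequence generating $\D$. Take $a\in\mathcal J_\delta$ containing $f_\delta(\nu_k)$ for infinitely many $k$, and put $O'=O\cap f_\delta^{-1}[a]$. So $\Md$ gives a club $E$ with $f_\delta[E\cap\delta]\in\mathcal J_\delta$ at all of its limit points.
\end{example}

The difficulty lies at limit stages. Measuring negates club guessing, so $\alpha$-properness is not available. Shelah's other method follows several generic filters for an initial segment of the iteration at once, and needs their clubs to have many common points. We arrange this by placing the clubs of one filter inside those of another. To that end we build a tree of iterations, in which each iterand can promise to stay inside the clubs that might be added at earlier nodes (sections~\ref{s-forcing} and~\ref{s-systems}). Such trees can be made arbitrarily long, because a countable rank can stand in for a genuine lower bound (section~\ref{s-good}). In an existentially closed tree, the pieces of a branch can be repeated above one another. This shows that the limit of the branch adds no reals (section~\ref{s-limit}). We do not claim that the resulting forcing is proper.

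Several ingredients are borrowed. Meeting a dense set inside a stationary open set is the idea behind Moore's posets \citep{MRP,EMM}. The bookkeeping with finitely many filters over a short tower of models is adapted from \citet[Ch.~XVIII]{PIF} and \citet{NNR}. \citet[\S4]{H} makes iterations of $P$-ideal forcings generic over one another, passing from a side condition in a larger model to the set of its possible values. Equation~\eqref{trace} uses the same device. The rank argument of section~\ref{s-closed} is of the kind used for homogeneous subtrees by \citet{RS}.

\subsection{Terminology}\label{s-term}

Throughout, $\omega_1$ means $\omega_1^V$. A \emph{stem} is a closed bounded subset of $\omega_1$ in $V$, possibly empty. We write $x<z$ if all of $x$ lies below all of $z$, and $x\sqsubseteq y$ if $y$ end-extends $x$. The \emph{segments} of a closed set $E$ are the sets $E\cap(\gamma+1)$.

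We force with complete Boolean algebras, and $u\le v$ means that $u$ is stronger. \emph{Distributive} means adding no $\omega$-sequences of ordinals. Iterations take inverse limits (of threads) at cofinality $\omega$, and direct limits elsewhere. Thus if each $u_n$ is the projection of $u_{n+1}$, then each $u_n$ is the projection of $\bigwedge_m u_m$. A condition is \emph{compatible with} a generic filter $H$ for an earlier stage if its projection is in $H$. We identify a property of generic filters with its Boolean value. So ``$H$ has an extension with a given property'' means that this value is compatible with $H$.

A \emph{model} is a countable $M\prec H_\theta$ containing the objects under discussion, where $\theta$ is regular and sufficiently large. We put $\delta_M=M\cap\omega_1$. A property is said to hold of an $M$-generic filter if its Boolean value belongs to that filter.

We shall consider families of $V$-generic filters that exist only after $\omega_1$ is collapsed. All the properties of such families defined below are Borel, once a large enough rank of $V$ is made countable. By $\Sigma^1_1$ absoluteness, the existence of such a family with a prescribed component $H$ is a statement of $V[H]$. For the same reason, what is proved about all such families over $V$ holds for families of $N$-generic filters over a model $N$, with the objects of $V$ ranging over $N$. We call this arguing \emph{inside $N$}.

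\section{The Forcing Notions}\label{s-forcing}

\begin{defn}
A \emph{stem filter} is a $\sigma$-complete filter $\F$ on the set of stems that contains all \emph{tail families} $\{z:z\cap\gamma=\emptyset\}$, and whose members all contain $\emptyset$ and some nonempty stem. Put
\[\Phi/z=\{w:z<w\text{ and }z\cup w\in\Phi\}.\]
A nonempty family $\Phi$ of stems is \emph{large} if it is downwards closed under $\sqsubseteq$ and $\Phi/z\in\F$ for all $z\in\Phi$.

The poset $\Q(\F)$ consists of the pairs $(x,\Phi)$ where $x$ is a stem, $\Phi$ is large, and $x<z$ for all $z\in\Phi$. We let $(y,\Psi)\le(x,\Phi)$ if $x\sqsubseteq y$ and $\Psi\subseteq\Phi/(y\setminus x)$.
\end{defn}

Large families are closed under countable intersections, and under $\Phi\mapsto\Phi/z$ for $z\in\Phi$. So countably many conditions with the same stem have a common extension. The union of the stems in a generic filter is a club $E$. It determines the filter: $(x,\Phi)$ is in the filter iff $x\sqsubseteq E$ and all segments of $E\setminus x$ are in $\Phi$.

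\begin{defn}
Consider an iteration $(P_i:i\le\ell)$ with iterands $\Q(\dot\F_i)$. A generic filter $G$ is determined by its \emph{code} $\{(i,\nu):\nu\in E_i\}$, where $E_i$ is the $i$th club. A \emph{patch} is a countable $\sigma\subseteq\ell\times\omega_1$ in $V$. If the symmetric difference of $\sigma$ and the code of $G$ codes a generic filter, we call that filter $G^\sigma$. Otherwise we put $G^\sigma=G$. The filters $G^\sigma$ are the \emph{variants} of $G$.

The iteration is a \emph{club iteration} if, for all $i<\ell$, the algebra $P_i$ is distributive and $\dot\F_i$ is \emph{invariant}, meaning that variants give it the same value.
\end{defn}

Being variants is an equivalence relation. The map $G\mapsto G^\sigma$ is induced by an involutive automorphism of $P_\ell$, also denoted by $\sigma$. The next argument is the usual one for homogeneous iterations \citep[cf.][]{DF}.

\begin{lem}\label{hom}
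Let $G$ be generic for a club iteration of length $\ell$, where $\ell$ is a successor or $P_\ell$ is distributive. Let $H$ be a variant of $G\res i$.
\begin{enumerate}
\item[(a)] Replacing $G\res i$ by $H$, and keeping the later clubs, gives a variant of $G$.
\item[(b)] If $w\in P_\ell$ is compatible with $H$, then some variant of $G$ includes $H\cup\{w\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Work in $V[H]=V[G\res i]$. By invariance and induction on $j\le\ell$, the quotients $P_j/H$ and $P_j/(G\res i)$ are isomorphic by a map that changes no club. This gives (a), and we identify the two quotients.

We prove the following by induction on $j$, for all $i$ and $H$ at once. Any two conditions $u,w\in P_j/H$ have extensions $u',w'$ with isomorphic cones, such that the codes of corresponding generic filters differ by a countable set.

At a successor step, first treat the projections. Corresponding filters are then variants, so they give the same last iterand. In that iterand the cones below $(x,\Phi\cap\Phi')$ and $(x',\Phi\cap\Phi')$ are isomorphic, by exchanging $x$ and $x'$. At a direct limit, extend $u$ and $w$ into an earlier stage and use (a). At an inverse limit, take $u,w$ to be threads and fix $j_0<j_1<\cdots$ cofinal in $j$. Having treated stage $j_n$, apply the induction hypothesis to the interval $[j_n,j_{n+1})$ in the extension by $P_{j_n}$, choosing the results by names. Nothing below $j_n$ is strengthened, so we obtain two threads and coherent isomorphisms.

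By density, $G$ contains such a $u'$ for the given $w$. The image of $G$ is as required. The difference of the codes lies in $V$ by the hypothesis on $\ell$.
\end{proof}

\section{Systems and Realizations}\label{s-systems}

\subsection{Patterns and promises}

\begin{defn}
A \emph{tree of iterations} $\Sigma$ of length $\alpha\ge1$ has \emph{nodes} $\beta<\alpha$. Each node carries a club iteration of some length $\ell_\beta<\omega_2$, with last algebra $\B_\beta$. For each $i<\ell_\beta$ it has an \emph{ancestor} $\beta|i<\beta$, which carries the first $i$ steps of this iteration, and $(\beta|i)|j=\beta|j$. Only the \emph{root} $0$ has $\ell_\beta=0$.

If $\ell_\beta$ is a successor then $\beta$ is a \emph{successor node}, and $\beta^-$ is its last ancestor. If $\ell_\beta$ is a limit then $\beta$ is a \emph{limit node}. For limit nodes we require that $\B_\beta$ be distributive and that the ancestors of $\beta$ be cofinal in $\beta$.
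\end{defn}

We consider families $G=(G_\beta:\beta<\alpha)$, where $G_\beta\subseteq\B_\beta$ is generic. For an ancestor $c$ of $\beta$, we write $G_\beta\res c$ for the induced filter on $\B_c$. The last club of $G_\beta$, at a successor node, is $E_\beta$. A \emph{variant} $G^\tau$ of $G$ is obtained by patching finitely many components. A \emph{rectangle} is a tuple $u=(u_\xi:\xi\in F)$ of nonzero $u_\xi\in\B_\xi$, with $F$ finite. We write $u\in G$ if $u_\xi\in G_\xi$ for all $\xi\in F$.

\begin{defn}\label{patterns}
The following notions are defined together, by recursion on the length of $\Sigma$.

A \emph{pattern} is a finite conjunction of clauses of three kinds:
\begin{enumerate}
\item[(i)] $w\in G_\beta$;
\item[(ii)] $G_\beta\res c=G_c^\sigma$, where $c$ is an ancestor of $\beta$;
\item[(iii)] $p$ holds and $E_\beta\setminus\gamma$ obeys $D$, where $\beta$ is a successor node and $(p,D)$ is a promise of $\Sigma\res\beta$.
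\end{enumerate}
A closed set \emph{obeys} $D$ in $G$ if each of its segments is contained in $D(u)$ for some $u\in G$.

An \emph{array} is a family $G$ with two properties. First, $G_\beta\res c$ is a variant of $G_c$ whenever $c$ is an ancestor of $\beta$. Second, if $\beta$ is a successor node and $(p,D)$ is a promise of $\Sigma\res\beta$ with $G\models p$, then a tail of $E_\beta$ obeys $D$.

A pattern is \emph{satisfiable} if some array satisfies it. It is \emph{satisfiable over} a generic $H\subseteq\B_c$ if some array with $G_c=H$ does. A set $U$ of rectangles on a fixed $F$ is \emph{dense in $p$} if every satisfiable pattern $p\wedge q$ is satisfied by an array that meets $U$.

A \emph{promise} is a pair $(p,D)$ where $p$ is a pattern and $D$ assigns closed subsets of $\omega_1$ to the rectangles on a fixed finite \emph{support}. Stronger rectangles must receive larger sets, and $\{u:D(u)\nsubseteq\gamma\}$ must be dense in $p$ for every $\gamma<\omega_1$.
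\end{defn}

\begin{lem}\label{inv}
Variants of arrays are arrays. If $G$ is an array and $G^\tau\models p$, then $G$ satisfies a pattern $q$ such that $\tau$ carries every array satisfying $q$ to one satisfying $p$. If moreover $(p,D)$ is a promise, then so is $(q,D\circ\tau)$.
\end{lem}

\begin{proof}
Use induction on the length. The first two assertions say that $\tau$ is a homeomorphism for the topology generated by the patterns. It therefore preserves density, which gives the third. A set obeys $D$ in $G^\tau$ iff it obeys $D\circ\tau$ in $G$. So the third assertion for $\Sigma\res\beta$ shows that $G^\tau$ meets the requirement on arrays at $\beta$.

Clauses of kinds (i) and (ii) translate directly, once clauses of kind (i) specify which patches act nontrivially. For a clause of kind (iii), take $\gamma'>\gamma$ above the patch at $\beta$. Require $E_\beta\setminus\gamma'$ to obey $D\circ\tau$. Then use clauses of kind (i) to fix the segment up to $\gamma'$, together with a rectangle witnessing that its patched version obeys $D$.
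\end{proof}

\begin{defn}\label{system}
Let $c$ be a node and $H\subseteq\B_c$ generic. The \emph{basic families} over $H$ are of three kinds. First come the tail families. Second, each sequence $\K=(\K_\delta)\in V[H]$ of dense families gives the family $\Phi(\K)$ of all stems $z$ such that, at every limit point $\delta$ of $z$, a tail of $z\cap\delta$ lies in a member of $\K_\delta$. Third, each promise $(p,D)$ with $p$ satisfiable over $H$ gives
\begin{equation}\label{trace}
\Phi(p,D)[H]=\{z:z\text{ obeys }D\text{ in some array }G\models p\text{ with }G_c=H\}.
\end{equation}
Let $\F_{\Sigma,c}[H]$ be the $\sigma$-complete filter generated by the basic families.

A \emph{system} is a tree of iterations in which the last iterand of every successor node $\beta$ is $\Q(\F_{\Sigma\res\beta,\beta^-})$.
\end{defn}

\begin{defn}\label{real}
A \emph{realization} of a system $\Sigma$ is an array $G$ with the following properties at every node $\beta$.
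\begin{enumerate}
\item[(a)] If $G\models p$ and $U$ is dense in $p$, in the sense of $\Sigma\res(\beta+1)$, then $G$ meets $U$.
\item[(b)] Let $\beta$ be a successor node, $H$ a variant of $G_{\beta^-}$, and $(p,D)$ a promise of $\Sigma\res\beta$. Let $E=y\cup(E_\beta\setminus\gamma)$ for a stem $y\subseteq\gamma$, and suppose that all segments of $E$ lie in $\Phi(p,D)[H]$. Then $E$ obeys $D$ in some variant of $G\res\beta$ that satisfies $p$ and has $H$ as its component at $\beta^-$.
\end{enumerate}
A \emph{realization over a model $M$} is a family $t=(t_\beta:\beta\in M\cap\alpha)\in V$ of $M$-generic filters that satisfies these definitions with all patches, patterns, promises, dense sets and ordinals taken from $M$.
\end{defn}

By lemma~\ref{inv}, variants of realizations are realizations.

\subsection{Ranks}

\begin{defn}\label{rank}
Let $t$ be a realization over $M$, let $c\in M$ be a node, and let $H\subseteq\B_c$ be generic. A \emph{request} for $(H,r)$ is a quadruple $(s,t',p,F)$, where $s<r$, $t'$ is a variant of $t$ with $t'_c\subseteq H$, $p\in M$ is a pattern true in $t'$, and $F\subseteq M$ is a finite set of nodes.

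By recursion on $r<\omega_1$, we say that $\rk_t(H)\ge r$ if $H$ includes a variant of $t_c$ and, for every request for $(H,r)$, the pattern
\[p[t',F,s]\;=\;p\wedge\bigwedge_{\beta\in F}\bigl(t'_\beta\subseteq G_\beta\text{ and }\rk_t(G_\beta)\ge s\bigr)\]
is satisfiable over $H$. The added conjuncts are clauses of kind (i). If $d\in M$ is $c$ or a descendant of $c$, then $\rk^d_t(H)\ge r$ means that $H$ has an extension to $\B_d$ of rank at least $r$.

A system is \emph{good} if the following holds for it and for each of its initial segments. For all large $\theta$, every $a\in H_\theta$ belongs to a model $N\prec H_\theta$ over which there are realizations giving the trivial filter at the root arbitrarily high countable rank.
\end{defn}

The system consisting of the root alone is good.

\begin{lem}\label{rankbasic}
\begin{enumerate}
\item[(a)] Patches in $M$ do not change the rank of $H$. In definition~\ref{rank} it suffices to consider one variant $t'$ with $t'_c\subseteq H$.
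\item[(b)] The rank does not drop when $t$ is restricted to an initial segment of $\Sigma$, or when $H$ is restricted to an ancestor in $M$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), use induction on $r$. Given $p$ true in $(t')^\tau$, take $q$ true in $t'$ as in lemma~\ref{inv}. Then $\tau$ carries arrays satisfying $q[t',F,s]$ to arrays satisfying $p[(t')^\tau,F,s]$. Both assertions follow.

The first part of (b) follows by restricting arrays. For the second, let $b$ be the ancestor and let $(s,t',p,F)$ be a request for $(H\res b,r)$. Choose $\sigma\in M$ with $t'_c\subseteq H^\sigma$. Add to $p$ the clause of kind (ii) that relates $t'_c$ to $t'_b$. An array answering this request over $H^\sigma$ has component $H\res b$ at $b$.
\end{proof}

\subsection{Existence of realizations}

Lemmas~\ref{extsucc}--\ref{goodfacts} are proved together, by induction on the length of the system. Each may use all four for proper initial segments.

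Suppose that $\beta>0$ and $\Sigma\res\beta$ is good. A pattern is \emph{normal at $\beta$} if it has the form
\begin{equation}\label{normal}
q\wedge(G_\beta\res c=G_c^\sigma)\wedge(w\in G_\beta)\wedge(E_\beta\setminus x\text{ obeys }D),
\end{equation}
where $q$ is a pattern of $\Sigma\res\beta$ implying that $w$ is compatible with $G_c^\sigma$. At a successor node, $c=\beta^-$, the condition $w$ is $(x,\dot\Phi)$, and $(q,D)$ is a promise. At a limit node, $c$ is any ancestor and the last conjunct is omitted.

Every pattern of $\Sigma\res(\beta+1)$ that is true in an array follows from a normal pattern true in that array. To see this, choose $c$ at or above all the ancestors mentioned, and any $\sigma$ that makes the second conjunct true. The other clauses of kind (ii) at $\beta$ then become clauses about $G_c$. Merge the clauses of kind (i) at $\beta$ into $w$. At a successor node, intersect the promises (lemma~\ref{goodfacts}(b)), take $x$ beyond their thresholds $\gamma$, and put into $q$ rectangles witnessing that they are obeyed up to $\max x$.

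For a model $N$, a family $\K\subseteq N$ is \emph{$N$-dense} if it satisfies the definition of a dense family with $\D$, $O$ and $O'$ ranging over $N$.

\begin{lem}\label{extsucc}
Let $\beta\in M$ be a successor node with $\Sigma\res\beta$ good, and put $c=\beta^-$. Let $t$ be a realization of $\Sigma\res\beta$ over $M$. Let $N$ be a model containing $M$ and $t$, and let $\K^n$ $(n<\omega)$ be $N$-dense families on $\delta_M$. Then $t$ extends to a realization $t^\frown g$ of $\Sigma\res(\beta+1)$ such that $g\res c=t_c$ and, for each $n$, a tail of the last club of $g$ lies in a member of $\K^n$.
\end{lem}

\begin{proof}
For each promise $(p,D)\in M$ with $t\models p$, take the closure in $\delta_M$ of $\bigcup_{u\in t}D(u)\cap\delta_M$. By lemma~\ref{goodfacts}(b), these sets form a club base $\D\in N$.

An \emph{approximation} consists of a condition $(x,\Phi)\in M[t_c]$ of the last iterand, a promise $(p,D)\in M$ with $t\models p$, and a $\D$-stationary open set $O\in N$. In passing to the next approximation we may shrink $O$ and intersect the promise with another one. We may also extend the condition, provided that the new part of the stem lies in $O$ and obeys $D$ in $t$. We use the following observation.

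\begin{itemize}
\item[$(*)$] Let $A\in M$ assign sets of nonempty stems to rectangles, monotonically. Suppose that for every $\gamma$, the set of $u$ such that $A(u)$ has a member above $\gamma$ is dense in $p$. Then there are $u\in t$ and $z\in A(u)\cap M$ with $z\subseteq O$.
\end{itemize}
Indeed, $(p,D_A)$ is a promise by lemma~\ref{goodfacts}(b). So some $\nu\in O$ lies in $D_A(u)$ for some $u\in t$. Choose $z\in A(u)\cap M$ inside an interval $(\gamma,\nu)\subseteq O$.

We carry out all of the following countably many tasks.

(1) \emph{Meet a dense open set in $M[t_c]$.} Let $A(u)$ consist of the nonempty $z\subseteq D(u)$ such that $u_c$ forces some extension of $(x,\Phi)$ with stem $x\cup z$ into the dense set. To apply $(*)$, fix $\gamma$ and suppose that $p\wedge q$ is satisfiable over $H$. In $V[H]$, intersect $\Phi$ with $\Phi(p\wedge q,D)[H]$ and with the tail family at $\gamma$. Extend the resulting condition into the dense set, adding a nonempty $z$. By \eqref{trace}, some array satisfying $p\wedge q$ contains a rectangle $u$ with $z\in A(u)$.

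(2) \emph{Adopt a promise in $M$ whose pattern is true in $t$.}

Tasks (1) and (2) already produce an array. They can equally be carried out over $V$, in a collapse, with $O=\omega_1$. This shows:
\begin{itemize}
\item[$(\dagger)$] Let $(p,D)$ be a promise and $G\models p$ a realization of $\Sigma\res\beta$. Then $G$ extends to an array such that $G_\beta\res c=G_c$, the filter $G_\beta$ contains any given $(x,\Phi)$, and $E_\beta\setminus x$ obeys $D$.
\end{itemize}

(3) \emph{Treat a normal pattern $p'\in M$ and a set $U\in M$ dense in $p'$.} By (1), arrange that $(x,\Phi)$ extends, or is incompatible with, the condition named in $p'$. If $p'$ is already refuted by $t$, by this decision or by $x$, do nothing. Otherwise adopt the promise of $p'$. Then strengthen $p$, keeping it true in $t$, so that $p'$ follows from
\[p^+=p\wedge(G_\beta\res c=G_c)\wedge((x,\dot\Phi)\in G_\beta)\wedge(E_\beta\setminus x\text{ obeys }D).\]
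Let $A(u)$ consist of the nonempty $z\subseteq D(u)$ for which there is $v\in U$ with two properties: $u$ is stronger than $v$ below $\beta$, and $u_c$ forces that some extension of $(x,\dot\Phi)$ with stem $x\cup z$ forces $v_\beta\in G_\beta$.

Suppose that $p\wedge q$ is satisfiable, and fix $\gamma$. By lemma~\ref{facts}(c) and $(\dagger)$, some array satisfies $p^+\wedge q$ and has $E_\beta\setminus x$ above $\gamma$. By density, some such array meets $U$. It then contains a rectangle $u$ such that $A(u)$ has a member above $\gamma$. So $(*)$ applies, and we extend the condition so that $U$ will be met.

(4) \emph{Treat an instance $H,(q,D'),y,\gamma$ of definition~\ref{real}(b).} Extend $x$ beyond $\gamma$, and put $z=y\cup(x\setminus\gamma)$. If $z\notin\Phi(q,D')[H]$, do nothing. Otherwise there is $u\in M$ such that $z\subseteq D'(u)$ and $q\wedge(u\in G)$ is satisfiable over $H$. By lemma~\ref{facts}(b), this pattern holds in some variant $t^\tau$ with component $H$ at $c$. Adopt the promise $D'\circ\tau$ given by lemma~\ref{inv}. Then $t^\tau$ will be the required variant.

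(5) \emph{Treat $\K^n$.} Take $O'\subseteq O$ and a member of $\D$ as in the definition of $N$-density. Replace $O$ by $O'$ and adopt the corresponding promise.

The conditions constructed generate the required filter $g$.
\end{proof}

\begin{lem}\label{extlim}
If $\beta\in M$ is a limit node and $\Sigma\res\beta$ is good, then every realization $t$ of $\Sigma\res\beta$ over $M$ extends to a realization of $\Sigma\res(\beta+1)$.
\end{lem}

\begin{proof}
An approximation now consists of an ancestor $c\in M$, a variant $t_c^\sigma$, and a condition $w\in\B_\beta\cap M$ compatible with this variant. We may strengthen $w$ into any dense set in $M$. By lemma~\ref{hom}, we may also pass to any higher ancestor, extending the variant. These steps produce an array. Carried out over $V$, they show:
\begin{itemize}
\item[$(\ddagger)$] Every realization $G$ of $\Sigma\res\beta$ extends to an array in which $G_\beta$ includes a given $G_c^\sigma$ and a given $w$ compatible with it.
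\end{itemize}

Let $U\in M$ be dense in a normal pattern $p'\in M$. Extend the approximation so that it decides $p'$, and suppose that the decision is positive. Choose $p$ true in $t$ so that $p\wedge(G_\beta\res c=G_c^\sigma)\wedge(w\in G_\beta)$ is normal and implies $p'$. Consider the rectangles $u$ such that, for some $v\in U$, $u$ is stronger than $v$ below $\beta$ and $u_c$ forces $v_\beta\wedge w$ to be compatible with $G_c^\sigma$. By $(\ddagger)$ they form a set dense in $p$. So $t$ contains one of them, and we replace $w$ by $v_\beta\wedge w$.
\end{proof}

\begin{lem}\label{facts}
Suppose that all proper initial segments of the system $\Sigma$ are good.
\begin{enumerate}
\item[(a)] Every realization of an initial segment, over a model or over $V$, extends to a realization of $\Sigma$.
\item[(b)] If $G$ is a realization and $p$ is satisfiable over $G_b$, then $p$ holds in a variant of $G$ with the same component at $b$.
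\item[(c)] Every generic $H\subseteq\B_b$ is a component of some realization, which can be chosen to satisfy any given pattern satisfiable over $H$. Satisfiability and density are the same in $\Sigma$ as in any initial segment containing the nodes concerned. A set is dense in $p$ iff every realization satisfying $p$ meets it.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), iterate the last two constructions and take unions at limits. Over $V$, omit task (5).

For (b), use induction on the largest node $\beta$ among $b$ and the nodes of $p$. The case $\beta=0$ is trivial. Take an array $G^0\models p$ with $G^0_b=G_b$. We may assume that $p$ has the form \eqref{normal}.

Suppose that $b<\beta$. By the induction hypothesis we may assume $G\models q$. At a limit node, finish with lemma~\ref{hom}(b). At a successor node, arrange $G_\beta\res c=G_c^\sigma$ by lemma~\ref{hom}(a). Some tail $E_\beta\setminus\gamma$ obeys $D$. By density, $G_\beta$ contains a condition $(y,\Psi)$ with $\max y\ge\gamma$ and $\Psi\subseteq\Phi$. Replace $E_\beta$ by $x\cup(E_\beta\setminus y)$.

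Suppose that $b=\beta$. Then $H=G^0_c$ is a variant of $G_c$, and $q$ is satisfiable over $H$. At a limit node, replace $G_c$ by $H$ and use the induction hypothesis. At a successor node, $G^0$ witnesses that all segments of $E_\beta\setminus x$ lie in $\Phi(q,D)[H]$, so definition~\ref{real}(b) applies.

For (c), note that realizations exist by (a). By lemma~\ref{hom}, they can contain any given $w\in\B_b$. So the statement that $H$ is a component of a realization has Boolean value $1$. Now (b) gives the first assertion, and (a) then gives the assertion about satisfiability. It follows that density passes down to initial segments. Hence, by definition~\ref{real}(a), a set dense in $p$ is met by every realization of $p$. The converse follows from the first assertion, and this characterization shows that density also passes upwards.
\end{proof}

\begin{lem}\label{goodfacts}
Let $\Sigma$ be good.
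\begin{enumerate}
\item[(a)] Let $\theta$ be large, $a\in H_\theta$, $F$ a finite set of nodes, and $N\mapsto r(N)<\omega_1$ a function in $V$. For every realization $G$ there are a model $N\prec H_\theta$ containing $a$, and a realization $T$ over $N$, such that $\rk_T(G_\beta)\ge r(N)$ for all $\beta\in F$.
\item[(b)] If $(p_1,D_1)$ and $(p_2,D_2)$ are promises, so is $(p_1\wedge p_2,D_1\cap D_2)$. If $A$ and $p$ are as in $(*)$, then $(p,D_A)$ is a promise, where
\[D_A(u)=\{\nu>0:\text{for all }\gamma<\nu\text{ some }z\in A(u)\text{ lies in }(\gamma,\nu)\}.\]
\item[(c)] Every $\B_c$ is distributive. Moreover $\F_{\Sigma,c}$ is an invariant name for a stem filter, and its basic families are large.
\end{enumerate}
\end{lem}

\begin{proof}
Let $q$ be satisfiable. By goodness and lemma~\ref{facts}(b), there are a model $N$ containing any given parameters, and a realization $T\models q$ over $N$, such that $q[T,F,r(N)]$ is satisfiable. So the rectangles witnessing (a) form a dense set, and (a) follows.

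In an array satisfying $q[T,F,0]$, consider the rectangle $u=(\bigwedge T_\beta:\beta\in F)$. If $(p,D)\in N$ is a promise with support in $F$ and $T\models p$, then $D(u)$ is unbounded in $\delta_N$. Hence $\delta_N\in D(u)$. Likewise $\delta_N\in D_A(u)$. This proves (b).

Taking $q$ to be ``$w\in G_c$'', we obtain an $N$-generic filter that contains $w$ and has a nonzero lower bound. So $\B_c$ is distributive.

Next, suppose that $w$ forces the patterns of countably many promises $(p_n,D_n)$ to be satisfiable. By distributivity we may assume that this sequence is in $V$. Take $N$ containing it, and $H\supseteq T_c\ni w$ with $\rk_T(H)\ge1$. For each $n$, lemma~\ref{facts}(b) gives a variant $T'\models p_n$ with $T'_c=T_c$. As above, $\{\delta_N\}\in\Phi(p_n,D_n)[H]$. This singleton also lies in every $\Phi(\K)$ and in every tail family from $N$. So $\F_{\Sigma,c}$ is forced to be a stem filter.

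By lemma~\ref{inv}, every basic family over $H^\sigma$ includes one over $H$, which gives invariance. Finally, suppose that $u$ witnesses $z\in\Phi(p,D)$. Then $\Phi(p,D)/z$ contains all members of $\Phi(p\wedge(u\in G),D)$ that lie above $z$. So $\Phi(p,D)$ is large. The other basic families are clearly large.
\end{proof}

The next lemma lets us combine ranks over several models.

\begin{lem}\label{stack}
Let $t$ be a realization of a good system over $M$, and let $H\subseteq\B_c$ be generic.
\begin{enumerate}
\item[(a)] Suppose that $\rk_t(H)\ge s+1$ and $p\in M$ is satisfiable over $H$. Then $p$ holds in a variant $t'$ with $t'_c\subseteq H$, and $p[t',F,s]$ is satisfiable over $H$ for every finite $F\subseteq M$.
\item[(b)] Suppose that $\rk^d_t(H)\ge s$. Then every variant $h\supseteq H\cap M$ of $t_d$ is included in an extension of $H$ of rank at least $s$. Such an $h$ can be chosen to contain any $w\in\B_d\cap M$ compatible with $H$.
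\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is lemma~\ref{facts}(b) inside $M$. For (b), take an extension $H'$ of rank at least $s$. The patch that carries $H'\cap M$ to $h$ does not affect $H$. The last assertion is lemma~\ref{hom}(b) inside $M$.
\end{proof}

\section{Good Systems}\label{s-good}

\subsection{Successor nodes}

\begin{lem}\label{succ}
Let $\beta$ be a successor node with $\Sigma\res\beta$ good, and put $c=\beta^-$. Let $t^+=t^\frown g$ be a realization of $\Sigma\res(\beta+1)$ over $M$, with last club $x$, and put $\delta=\delta_M$. Let $T$ be a realization of $\Sigma\res\beta$ over a model $N$ containing $M$ and $t$. Assume that a tail of $x$ lies in a member of $\dot\K_\delta[h]\cap N$, for every variant $h$ of $T_c$ and every name $\dot\K\in M$ for a sequence of dense families.

Let $s\in N$, and let $H$ be generic at a node in $M\cap\beta$, with $\rk_t(H)\ge1+s$ and $\rk_T(H)\ge s$. Then $\rk_{t^+}(H)\ge s$. If the node is $c$ and $g\res c\subseteq H$, then some condition with stem $x\cup\{\delta\}$ forces over $V[H]$ that $\rk_{t^+}(G_\beta)\ge s$.
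\end{lem}

There are only countably many families $\dot\K_\delta[h]\cap N$, and they are $N$-dense because $\B_c$ is distributive. So lemma~\ref{extsucc} can always secure the assumption on $x$.

\begin{proof}
We may assume that $t_c=g\res c$. Call a filter $H$ at $\xi<\beta$ \emph{$s$-fit} if it satisfies the two rank inequalities and $t_\xi\subseteq H$. By lemma~\ref{rankbasic}(a) it suffices to treat such filters. For $s'<s$, a pattern $q\in M$ true in $t$, and a finite $F\subseteq M\cap\beta$, put
\[q^*=q\wedge\bigwedge_{\eta\in F}(G_\eta\text{ is $s'$-fit}).\]
This pattern is satisfiable over every $s$-fit filter. To see this, apply lemma~\ref{stack}(a) for $T$ to the pattern $q[t,F,1+s']\in N$.

Let $H$ be $s$-fit at $c$. We first show that the last coordinate of $g$ has a lower bound in $V[H]$. Let $(y,\Phi)$ be in it. By density we may assume that $\Phi$ is a countable intersection of basic families. We claim that $z=(x\setminus y)\cup\{\delta\}$ lies in each of them.

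For $\Phi(\K)$, the limit points below $\delta$ are handled by the genericity of $g$. The point $\delta$ is handled by the assumption on $x$, since $H\cap N$ is a variant of $T_c$. For $\Phi(q,D)$, definition~\ref{real}(b) gives a variant $t'\models q$ with $t'_c=t_c$ in which $x\setminus y$ obeys $D$. Since $\rk_t(H)\ge1$, some array over $H$ satisfies $q$ and includes $t'$ on the support of $D$. Then $z\subseteq D(u)$ for $u=(\bigwedge t'_\eta)_\eta$, because $D(u)$ is closed. This proves the claim.

Hence $g$ has a lower bound $(x\cup\{\delta\},\Psi)$ over $H$. Let $\Psi^s_H$ be the intersection of $\Psi$ with all the families $\Phi(q^*,D)[H]$. Here $(q,D)\in M$ ranges over the promises with $t\models q$, the set $F$ includes the support of $D$, and $s'<s$.

We prove both conclusions by induction on $s$, using the condition $(x\cup\{\delta\},\Psi^s_H)$. Consider a request $(s',t^+,p,F\cup\{\beta\})$ with $F\subseteq\beta$. We may assume that $p$ is normal, with $\sigma=\emptyset$, stem $y$ and promise $(q,D)$. We may also assume that $F$ contains $c$ and the support of $D$. Note that $(x\setminus y)\cup\{\delta\}$ obeys $D$ in every array satisfying $q^*$.

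Suppose that the request is for an $s$-fit filter. Take a realization $G\models q^*$ of $\Sigma\res\beta$ over that filter. Extend it by $(\dagger)$, using the condition $(x\cup\{\delta\},\Psi^{s'}_{G_c})$ and the promise $(q,D)$. By the induction hypothesis, the resulting array answers the request.

Suppose instead that the request is for a generic $H^+\supseteq H$ containing $(x\cup\{\delta\},\Psi^s_H)$. Let $E$ be its last club. All segments of $E\setminus y$ lie in $\Phi(q^*,D)[H]$. Take a realization with component $H^+$ and apply definition~\ref{real}(b). This gives an array over $H^+$ satisfying $p\wedge q^*$. By the induction hypothesis it answers the request.
\end{proof}

\begin{cor}\label{addsucc}
If $\Sigma$ is good and $c$ is a node, then adding a successor node $\beta$ with $\beta^-=c$ at the end of $\Sigma$ gives a good system.
\end{cor}

\begin{proof}
The result is a system by lemma~\ref{goodfacts}(c). Take $M$ as in the goodness of $\Sigma$. Given $r$, take $t$ over $M$, and then $T$ over a suitable $N$, giving the root ranks at least $1+r$ and $r$. Apply lemmas~\ref{extsucc} and~\ref{succ}.
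\end{proof}

\subsection{Branches}

Let $\Sigma$ be good, of limit length $\lambda$. A \emph{branch} is a cofinal set $B$ of nodes that is linearly ordered by ancestry, is closed under ancestors, and has order type below $\omega_2$. Let $\B_B$ be the limit of the iterations along $B$. If $\B_B$ is distributive, then $\Sigma^\frown B$ denotes the system obtained by adding it as a limit node $\lambda$.

A request $(s,t',p,F)$ is \emph{linked at $b$} if $b=\max(F\cap B)$ and $p$ contains clauses of kind (ii) relating $b$ to all the other nodes of $F\cap B$. By enlarging $p$ and $F$, any request can be linked at any sufficiently high $b\in B\cap M$.

\begin{lem}\label{crit}
Let $t$ be a realization of $\Sigma$ over $M$. Let $\LL(s)$, for $s\le r$, be classes of generic filters at nodes in $M$, each filter including a variant of the corresponding component of $t$. Assume:
\begin{enumerate}
\item[(i)] For every $H\in\LL(s)$ and every request $(s',t',p,F)$ for $(H,s)$, some array $G\models p$ over $H$ has $t'_\beta\subseteq G_\beta\in\LL(s')$ for all $\beta\in F$.
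\end{enumerate}
Then $\rk_t\ge s$ on $\LL(s)$.

Suppose further that $B\in M$ is a branch, and that there are classes $\LL^+(s)\subseteq\LL(s)$ at nodes of $B$ such that:
\begin{enumerate}
\item[(ii)] Each request in (i) has an enlargement, linked at some $b$, for which the array can be chosen with $G_b\in\LL^+(s')$.
\item[(iii)] Each member of $\LL^+(s)$ has extensions in $\LL^+(s)$ at arbitrarily high nodes of $B\cap M$.
\end{enumerate}
Let $g$ be an $M$-generic filter on $\B_B$ whose restrictions are variants of the components of $t$. If some $\LL^+(s)$ is nonempty, then $g$ has a nonzero lower bound. If $\B_B$ is distributive and $t^+=t^\frown g$ is a realization of $\Sigma^\frown B$, then $\rk_{t^+}\ge s$ on $\LL(s)$ and $\rk^\lambda_{t^+}\ge s$ on $\LL^+(s)$.
\end{lem}

\begin{proof}
The first assertion follows by induction on $s$.

For the rest, enlarge the classes so that they decrease as $s$ grows and are closed under patches in $M$. Also add to $\LL^+(s)$ and $\LL(s)$ all restrictions of members of $\LL^+(s)$ to ancestors in $M$. The hypotheses persist, by lemma~\ref{hom}(a) and the proof of lemma~\ref{rankbasic}. Now in (i) all components at nodes of $F\cap B$ can be taken in $\LL^+(s')$. In (iii) we can reach every higher node of $B\cap M$.

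For $b\in B\cap M$, let $u^s_b$ be the Boolean value of ``$g\res b\subseteq G_b\in\LL^+(s)$''. If $b<b'$, then $u^s_b$ is the projection of $u^s_{b'}$. Indeed, a filter containing $u^s_b$ has an extension in $\LL^+(s)$ at $b'$, and the patch that makes this extension include $g\res b'$ does not affect the given filter. So $u^s=\bigwedge_b u^s_b$ projects to every $u^s_b$. It is a lower bound of $g$, since the threads, or the conditions of the direct limit, are dense. This gives the assertion about lower bounds.

It remains to prove, by induction on $s$, that $\rk_{t^+}(H)\ge s$ whenever $H\in\LL(s)$ or $u^s\in H$. After patching, we need only consider requests $(s',t^+,p,F\cup\{\lambda\})$ with $F\subseteq\lambda$. We may assume that $p$ has the form \eqref{normal} at $\lambda$, with $c\in F$. Let $q^*$ say that $q$ holds, that $t_\beta\subseteq G_\beta\in\LL(s')$ for all $\beta\in F$, and that $G_c\in\LL^+(s')$.

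If $H\in\LL(s)$, take a realization $G\models q^*$ of $\Sigma$ over $H$. Then $u^{s'}$ is compatible with $G_c^\sigma$, and $(\ddagger)$ supplies the required array. If $u^s\in H$, then $(H\res c)^\sigma\in\LL(s)$, so $q^*$ is satisfiable over this filter. Take a realization of $\Sigma^\frown B$ with component $H$, and replace its component at $c$ by $(H\res c)^\sigma$. Now apply lemma~\ref{facts}(b) below $\lambda$.
\end{proof}

\subsection{Embeddings}

\begin{defn}
An \emph{embedding} of a system $\Sigma$ into a good system $\Sigma'$ is an increasing map $e$ of nodes that preserves iterations and ancestors, such that $G\circ e$ is a realization of $\Sigma$ whenever $G$ is a realization of $\Sigma'$.
\end{defn}

By lemma~\ref{facts}(a), an embedding remains one if its domain is shortened, or if its target is replaced by a good end-extension or by an initial segment containing the range.

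Three further facts follow together, by induction on the length of $\Sigma$. First, $e$ carries promises to promises, and hence patterns to patterns, by the last assertion of lemma~\ref{facts}(c). Second, $\rk_{T\circ e}\ge\rk_T$ for realizations $T$ over models containing $e$. For this, answer the image of a request by a realization of $\Sigma'$, and compose with $e$. Third, and consequently, $\Sigma$ is good.

Let $\eps(M,\alpha)$ be the ordinal power $\omega^{\operatorname{otp}(M\cap\alpha)}$. Note that $\eps(M,\alpha')+\eps(M,\alpha)=\eps(M,\alpha)$ for $\alpha'\in M\cap\alpha$.

The next lemma is our main tool. It extends one realization in $V$ so as to suit several generic filters, which may come from different copies of $\Sigma$.

\begin{lem}\label{transfer}
Let $e:\Sigma\to\Sigma^1$ and $e_l:\Sigma\to\Sigma^2$ $(l<k<\omega)$ be embeddings of good systems. Let $\alpha$ be the length of $\Sigma$, and suppose that $1\le\alpha_0\le\alpha$ and that $\alpha_0$ is not a limit node. Let $t$ be a realization of $\Sigma^1\res\gamma$ over $M$, where $e,\gamma\in M$ and $e^{-1}[\gamma]=\alpha_0$. Let $G$ be a realization of $\Sigma^2$.

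For each $l$, let $d_l\in M$ be a node of $\Sigma$, and let $c_l$ be the last node below $\alpha_0$ among $d_l$ and its ancestors. Let $H_l$ be a variant of $G_{e_l(c_l)}$ with
\[\rk_{t\circ e}(H_l)\ge\eps(M,\alpha)+r_l.\]
Then $t$ extends to a realization $t^*\in V$ of $\Sigma^1$ over $M$ such that $\rk^{d_l}_{t^*\circ e}(H_l)\ge r_l$ for all $l$.
\end{lem}

\begin{proof}
We use induction on $\alpha$. If $\alpha=\alpha_0$, any extension works.

\emph{Case 1: $\alpha=\beta+1$, where $\beta\ge\alpha_0$ is a successor node.} Apply the induction hypothesis to $\Sigma\res\beta$ and $\Sigma^1\res e(\beta)$, with $1+r_l$ in place of $r_l$, and with $\beta^-$ in place of each $d_l$ that equals $\beta$. This gives an extension $t_1$. By lemma~\ref{hom}, the resulting extensions $H'_l\supseteq H_l$, of rank at least $1+r_l$, can be taken to be variants of components of $G$.

By lemma~\ref{goodfacts}(a) there is a realization $T$ of $\Sigma^2$ with $\rk_T(H'_l)\ge r_l$ for all $l$, over a model $N$ that contains $M$, $t_1$, the $e_l$, the $r_l$ and the patches involved. Extend $t_1$ at $e(\beta)$ by lemma~\ref{extsucc}, so that the assumption of lemma~\ref{succ} holds for every $T\circ(e_l\res\beta)$. Continue arbitrarily to a realization of $\Sigma^1$. Lemma~\ref{succ} gives the conclusion. When $d_l=\beta$, apply it after patching $H'_l$ in $M$, and then patch back.

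\emph{Case 2: $\alpha=\lambda$ is a limit ordinal, or $\alpha=\lambda+1$ where $\lambda$ is a limit node.} Here $\lambda>\alpha_0$. Choose nodes $\alpha_0\le b_1<b_2<\cdots$ cofinal in $M\cap\lambda$, with $b_1$ above every $d_l<\lambda$. If $\lambda$ is a node, choose them among its ancestors. Put $\alpha_n=b_n+1$ for $n\ge1$. As in Case~1, choose $T$ over a model $N$ containing all the data from $V$, such that $\rk^{d_l}_{T\circ e_l}(H_l)\ge r_l$ for all $l$.

In $V$, we build realizations $t=t_0\subseteq t_1\subseteq\cdots$, where $t_n\in N$ is a realization of $\Sigma^1\res e(\alpha_n)$ for $n\ge1$. We also build a growing finite list of \emph{items} $(l,\xi,h,s)$. Here $\xi\in M\cap\alpha_n$, the filter $h$ is a variant of $T_{e_l(\xi)}$, and at stage $n$
\begin{equation}\label{item}
\rk_{t_n\circ e}(h)\ge\eps(M,\lambda)+s.
\end{equation}
Some items are \emph{marked}. We start with the items $(l,c_l,H_l\cap N,r_l)$, marking those with $d_l=\lambda$.

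To obtain $t_{n+1}$, apply the induction hypothesis inside $N$, with $T$ in place of $G$. This preserves \eqref{item}. In the same application, extend each marked item at the last ancestor of $\lambda$ below $\alpha_n$ to a new marked item at $b_{n+1}$, with the same $l$ and $s$. When $n=0$, also extend each initial item with $d_l<\lambda$ to an item at $d_l$. Lemma~\ref{hom} lets us choose these extensions as variants of components of $T$.

Next we treat one item $(l,\xi,h,s)$ and one request $(s',t',p,F)$ for $(h,s)$, relative to $t_{n+1}\circ e$. If $\lambda$ is a node, first link the request at $b_{n+1}$. By \eqref{item} and lemma~\ref{facts}(b), the pattern $p[t',F,\eps(M,\lambda)+s']$ holds in a variant $T'$ of $T\circ e_l$ with $T'_\xi=h$. Add the items $(l,\beta,T'_\beta,s')$ for $\beta\in F$. If $\lambda$ is a node, mark the one at $b_{n+1}$. By bookkeeping, every request for every item is eventually treated. Let $t^*$ be any realization of $\Sigma^1$ extending $\bigcup_n t_n$.

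Let $\LL(s)$ consist of the filters $H$ such that $h\subseteq H$ and $\rk_{T\circ e_l}(H)\ge s$ for some item $(l,\xi,h,s)$. Let $\LL^+(s)$ consist of those for which the item is marked and $\rk^\lambda_{T\circ e_l}(H)\ge s$. We verify the hypotheses of lemma~\ref{crit}.

Given a request, take the variant $T'$ with which it was treated. Then $p[T',F,s']$ is satisfiable over $H$, which gives (i). For (ii), let the request be linked at $b$. Patch $T'$ at $\lambda$ so that $T'_\lambda\res b=T'_b$. Then add $\lambda$ to $F$, and add the clause $G_\lambda\res b=G_b$ to $p$. Condition (iii) follows from lemma~\ref{stack}(b), applied to the successive marked extensions.

If $d_l=\lambda$, then $H_l\in\LL^+(r_l)$. If $d_l<\lambda$, then $H_l$ has an extension at $d_l$ in $\LL(r_l)$, again by lemma~\ref{stack}(b). Lemma~\ref{crit} completes the proof.
\end{proof}

Taking $\alpha_0=1$, we see that a good system has, over \emph{every} model, realizations giving the root arbitrarily high rank.

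\subsection{Unions}

\begin{lem}\label{union}
A system $\Sigma$ of limit length $\lambda$ is good if all of its proper initial segments are good.
\end{lem}

\begin{proof}
Fix a model $M\prec H_{\theta_0}$ and an ordinal $0<r<\omega_1$. Fix successor ordinals $1=\alpha_0<\alpha_1<\cdots$ cofinal in $M\cap\lambda$, and a fast increasing sequence $(\theta_s:s\le r)$ of regular cardinals.

At stage $n$ we have a finite set $S\subseteq r+1$ containing $0$ and $r$. For each $s\in S$ we have a model $N_s\prec H_{\theta_s}$, with $N_0=M$, and a realization $T_s$ of $\Sigma\res\alpha_n$ over $N_s$. For $s>0$, the model $N_s$ contains $r$, the sequence $(\theta_j:j<s)$, and all $N_j$ and $T_j$ with $j\in S\cap s$. We also have a finite list of items $(s,\xi,h)$, where $s\in S$, $\xi\in M$, the filter $h$ is a variant of $(T_s)_\xi$, and
\begin{equation}\label{levels}
\rk_{T_j}(h)\ge\eps(N_j,\lambda)+s\qquad\text{for all }j\in S\cap s.
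\end{equation}
We start with $S=\{0,r\}$ and a single item, the trivial filter at the root with $s=r$.

To pass from $\alpha_n$ to $\alpha_{n+1}$, extend $T_r$ arbitrarily, and then work downwards through $S$. If $j<j'$ are consecutive in $S$, extend $T_j$ by lemma~\ref{transfer} inside $N_{j'}$. Use identity embeddings, the new $T_{j'}$ in place of $G$, and the filters $h\cap N_{j'}$ from the items with $s\ge j'$. This preserves \eqref{levels}.

Next we treat one item $(s,\xi,h)$ and one request $(s',t',p,F)$ for $(h,s)$, relative to $T_0$. If $s'\notin S$, we first add it. To do so, apply lemma~\ref{goodfacts}(a) inside $N_{j'}$, where $j'$ is the next element of $S$ above $s'$. This gives $N_{s'}$ and $T_{s'}$ such that \eqref{levels} holds for $j=s'$ too.

Let $0=j_0<\dots<j_m=s'$ list $S\cap(s'+1)$. Put $p_0=p$ and $T'_0=t'$, and define
\[p_{i+1}=p_i[T'_i,F,\eps(N_{j_i},\lambda)+s']\qquad(i\le m).\]
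Here $T'_{i+1}$, for $i<m$, is a variant of $T_{j_{i+1}}$ that satisfies $p_{i+1}$ and whose component at $\xi$ is included in $h$. By \eqref{levels} and lemma~\ref{stack}(a), these variants exist and every $p_i$ is satisfiable over $h$. Add the items $(s',\beta,(T'_m)_\beta)$ for $\beta\in F$. They satisfy \eqref{levels} because $T'_m\models p_m$.

Arrange that all requests are treated, and let $t$ be the union of the realizations $T_0$. We claim that $\rk_t(H)\ge s$ whenever $(s,\xi,h)$ is an item and $h\subseteq H$. Given a request, the corresponding pattern $p_{m+1}$ is satisfiable over $H$. In an array satisfying it, the components at $F$ include items with first coordinate $s'$. So the claim follows by induction on $s$. In particular the root has rank at least $r$.
\end{proof}

\subsection{The chain condition}

The following argument is a version of Shelah's properness isomorphism condition \citep[Ch.~VIII]{PIF}. It is the only place before section~\ref{s-model} where $\ch$ is used.

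\begin{lem}[$\ch$]\label{cc}
Every algebra $\B_d$ of a good system $\Sigma$ has the $\aleph_2$-cc.
\end{lem}

\begin{proof}
Let $\aleph_2$ conditions be given. Put each of them into a model containing $\Sigma$, $d$ and a fixed surjection of $\omega_1$ onto $\ell_d$. By $\ch$ there are two of the conditions, $w\in M$ and $w'\in M'$, and an isomorphism $j:M\to M'$ that fixes these parameters and has $j(w)=w'$.

Then $j$ fixes $M\cap\ell_d$ pointwise. So it fixes the ancestors of $d$ in $M$, and the patches in $M$ at these nodes and at $d$. If $t$ is a realization over $M$, then its image $jt$ is one over $M'$. Suppose that a filter $H$ at $d$, or at one of these ancestors, includes variants of the corresponding components of both $t$ and $jt$. Then $H\cap M'=j[H\cap M]$, because these two filters have the same code.

We repeat the proof of lemma~\ref{transfer} for the pair $(t,jt)$. All embeddings are now inclusions into $\Sigma$, and on the side of $M'$ all nodes and lengths are moved by $j$. Each $H_l$ comes with a rank hypothesis, and a corresponding conclusion, for $t$, for $jt$, or for both. In the last case $d_l$ is $d$ or an ancestor of $d$, and we require a \emph{single} extension having both ranks. The model $N$ is chosen to contain $M'$ and $j$.

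In Case~1, choose the new club to satisfy the countably many families arising from both sides. For a filter with both hypotheses and $d_l=\beta$, one patch makes it include both $g\res\beta^-$ and its image under $j$. Lemma~\ref{succ} then gives two conditions with the same stem, and these are compatible.

In Case~2, each item maintains \eqref{item} on one side or on both. Extensions of an item maintain the same sides as the item. Requests are treated on each side separately, and they create items for that side only. So lemma~\ref{crit} applies on each side. For a filter with both hypotheses and $d_l=\lambda$, form the condition $u^s$ of that lemma using only the marked items that maintain both sides. This condition lies below the conditions $u^s$ of both sides, and so it forces both ranks.

Apply the result with $\alpha_0=1$ and with target node $d$. We obtain a generic filter that includes $h\cup j[h]$ for some $M$-generic $h$. By lemma~\ref{hom}, a patch in $M$ arranges that $w\in h$. Hence $w$ and $w'$ are compatible.
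\end{proof}

\section{Limit Nodes}\label{s-limit}

\subsection{Repeating a system}

\begin{lem}\label{scheme}
Let $\Sigma$ be good, of limit length $\lambda$, and let $B\in M$ be a branch. Let $\lambda_0<\lambda_1<\cdots$ be successor nodes in $B\cap M$, cofinal in $M\cap\lambda$, and put $\Sigma_n=\Sigma\res\lambda_n$. Suppose that there are a good system $\Sigma^*$ of limit length, and nonempty countable sets $\E_n$ of embeddings $\Sigma_n\to\Sigma^*$ with bounded ranges. Suppose that each $e\in\E_n$ has extensions $e'\in\E_{n+1}$ with $e'(\lambda_n)$ arbitrarily high in $\Sigma^*$.

Then for every $r<\omega_1$ there are a realization $t$ of $\Sigma$ over $M$, and classes satisfying (i)--(iii) of lemma~\ref{crit}, such that the root filter lies in $\LL(r)$.
\end{lem}

\begin{proof}
Put $b_n=\lambda_n^-$. Take models $M=N_0\in N_1\in N_2\in N_3$, where $N_1$ contains $r$ and all the data. Put $\eps_i=\eps(N_i,\lambda)$.

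At stage $k$ we have a realization $t_k\in N_1$ of $\Sigma_k$ over $M$, and a realization $T\in N_2$ of a proper initial segment of $\Sigma^*$ over $N_1$. Both are only ever extended. We also have a finite list of items $(n,e,\xi,h,s)$. Here $n\le k$, the range of $e\in\E_n$ lies in the initial segment realized by $T$, $\xi\in M\cap\lambda_n$, the filter $h$ on $\B_\xi$ is $N_2$-generic, and $s\le r$. We maintain
\begin{equation}\label{three}
\rk_{t_k}(h)\ge\eps_0+s,\qquad
\rk_{T\circ e}(h)\ge\eps_1+s,\qquad
\rk^{b_k}_{t_k}(h)\ge\eps_0+s\ \text{ if }\xi=b_n.
\end{equation}
The second inequality concerns only the copy $e$. It is therefore unaffected when $T$ is extended. By lemma~\ref{transfer} we can start with $k=0$ and one item, the root filter with $s=r$.

\emph{Passing from $k$ to $k+1$.} For each item, choose an extension of its embedding in $\E_{k+1}$. Extend $T$ arbitrarily, within $N_2$, to cover the ranges of these extensions. Apply lemma~\ref{transfer} inside $N_1$, with $T$ in place of $G$, the chosen extensions as the $e_l$, and the filters $h\cap N_1$ as the $H_l$. For an item with $\xi=b_n$, also include an extension of $h\cap N_1$ at $b_k$ of rank at least $\eps_0+s$, with target node $b_{k+1}$. By lemma~\ref{hom}, this extension can be taken to be a variant of a component of $T$. We obtain $t_{k+1}\in N_1$ preserving \eqref{three}.

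\emph{Tasks.} A task consists of an item $(n,e,\xi,h,s)$, a number $m>n$, a realization $S\in N_3$ of $\Sigma_m$ over $N_2$ such that $h$ is a variant of $S_\xi$, and one of the following:
\begin{itemize}
\item a request $(s',t',p,F)$ for $(h,s)$ relative to $t_m$, linked at $b_m$;
\item the instruction to \emph{continue}, allowed when $\xi=b_n$.
\end{itemize}
There are countably many tasks, and we treat each one at some stage $k\ge m$.

To treat a task, choose $e'\in\E_m$ extending $e$, with $e'(\lambda_n)$ beyond the initial segment realized by $T$. Apply lemma~\ref{transfer} inside $N_2$, with $N_1$ in place of $M$, the embedding $e'$ in place of $e$, and $S$ in place of $G$. This extends $T$ so that $\rk_{T\circ e'}(h)\ge\eps_1+s$. If $\xi=b_n$, we also obtain $\rk^{b_m}_{T\circ e'}(h)\ge\eps_1+s$.

For a request, let $p_1$ be the pattern
\[p\wedge\bigl(\rk^{b_k}_{t_k}(G_{b_m})\ge\eps_0+s'\bigr)\wedge\bigwedge_{\beta\in F}\bigl(t'_\beta\subseteq G_\beta\text{ and }\rk_{t_k}(G_\beta)\ge\eps_0+s'\bigr).\]
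It lies in $N_1$. It is satisfiable over $h$, as one sees from \eqref{three} after linking the request at $b_k$. By lemma~\ref{stack}(a), so is
\[p_2=p_1\wedge\bigwedge_{\beta\in F}\bigl(\rk_{T\circ e'}(G_\beta)\ge\eps_1+s'\bigr).\]
Since $p_2\in N_2$, it holds in a variant $S'$ of $S$ with $S'_\xi=h$. Add the items $(m,e',\beta,S'_\beta,s')$ for $\beta\in F$.

For the instruction to continue, let $w$ be the Boolean value of
\[\rk^{b_k}_{t_k}(G_{b_m})\ge\eps_0+s\quad\text{and}\quad\rk_{T\circ e'}(G_{b_m})\ge\eps_1+s.\]
By \eqref{three} and lemma~\ref{stack}(b), $w$ is compatible with $h$. Choose a variant $h'$ of $S_{b_m}$ including $h\cup\{w\}$, and add the item $(m,e',b_m,h',s)$. In both cases the new items satisfy \eqref{three}.

\emph{The classes.} Put $t=\bigcup_k t_k$. Let $H\in\LL(s)$ if there are an item $(n,e,\xi,h,s)$ with $h\subseteq H$, and realizations $S$ and $R$ of $\Sigma_n$, over $N_2$ and $N_3$ respectively, such that
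\begin{equation}\label{top}
\rk_S(H)\ge\eps_2+s\quad\text{and}\quad\rk_R(H)\ge\eps_3+s.
\end{equation}
Let $H\in\LL^+(s)$ if moreover $\xi=b_n$. The root filter lies in $\LL(r)$ by lemma~\ref{transfer}.

Let $H\in\LL(s)$ and $m>n$. Apply lemma~\ref{transfer}, using any realization of $\Sigma_m$ with component $H$. It extends $S$ and $R$ to $\Sigma_m$ while preserving \eqref{top}. If $\xi=b_n$, we also obtain \eqref{top} with $\rk^{b_m}$ in place of $\rk$. Since $H\cap N_3$ is $N_3$-generic, a realization $S$ with these properties can be found in $N_3$. So the tasks involving this item, $m$ and $S$ have all been treated.

Given a request, choose $m$ large and link the request at $b_m$. Let $p_2$ and $S'$ come from the corresponding task. The pattern $p_2[S',F,\eps_2+s']$ lies in $N_3$ and is satisfiable over $H$. By lemma~\ref{stack}(a), it remains satisfiable when we add $\rk_R(G_\beta)\ge\eps_3+s'$ for all $\beta\in F$. This proves (i) and (ii).

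For (iii), let $h'$ come from the instruction to continue. By lemma~\ref{stack}(b) for $S$, the Boolean value of ``$h'\subseteq G_{b_m}$ and $\rk_S(G_{b_m})\ge\eps_2+s$'' is compatible with $H$. This value lies in $N_3$. So lemma~\ref{stack}(b) for $R$ gives an extension of $H$ at $b_m$ that lies in $\LL^+(s)$.
\end{proof}

\subsection{Closed systems}\label{s-closed}

With the usual choice of names, every club iteration of length below $\omega_2$ lies in $V_{\omega_2}$. Every pattern or promise is then coded by a finite tuple of nodes and an element of $V_{\omega_2}$. Put $\kappa=|V_{\omega_2}|$. From now on, all systems have length below $(2^\kappa)^+$. An \emph{extension} of a system means a good end-extension, not necessarily proper.

\begin{defn}
A \emph{plan} is a good system $\Pi$ of length below $\kappa^+$, together with nodes $0<\lambda_0<\lambda_1<\cdots$. Let $e$ embed $\Pi\res\lambda_n$ into a good system $\Sigma$. A \emph{continuation of $e$ beyond $\Sigma$} is an embedding $e'\supseteq e$ of $\Pi\res\lambda_{n+1}$ into an extension $\Sigma'$ of $\Sigma$, such that $e'(\lambda_n)$ is not a node of $\Sigma$.

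By recursion on the ordinal $\rho$, we say that $e$ is \emph{$\rho$-dead in $\Sigma$} if every continuation $e'$ beyond $\Sigma$ is $\rho'$-dead in some extension of its target $\Sigma'$, for some $\rho'<\rho$. We say that $e$ is \emph{alive in $\Sigma$} if it is not $\rho$-dead in any extension of $\Sigma$, for any $\rho$.

A good system $\Sigma$ is \emph{closed} if, for every plan and every $\rho$, each such embedding into $\Sigma$ that is $\rho$-dead in some extension is already $\rho$-dead in $\Sigma$.
\end{defn}

Being $\rho$-dead and being alive both persist to extensions. If $e$ is alive in $\Sigma$, then some continuation beyond $\Sigma$ is alive in its target. Otherwise $e$ would be $\rho$-dead in $\Sigma$ for large $\rho$, since the continuations form a set.

\begin{lem}\label{closed}
Every good system has a closed extension.
\end{lem}

\begin{proof}
For a given system, there are at most $2^\kappa$ pairs consisting of a plan and an embedding into that system. Treat them one after another. For each pair that is not alive, extend the current system so as to make the embedding $\rho$-dead with the least possible $\rho$. Take unions at limits, by lemma~\ref{union}.

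Repeat this procedure $\kappa^+$ times, adding at least one node each time by corollary~\ref{addsucc}. The range of any embedding into the final system has size at most $\kappa$. It is therefore bounded, and so the embedding has been treated.
\end{proof}

\begin{lem}\label{addlimit}
Let $\Sigma$ be good, of limit length, and let $B$ be a branch. Suppose that $\Sigma\res b$ is closed for every successor node $b\in B$. Then $\B_B$ is distributive and $\Sigma^\frown B$ is good.
\end{lem}

\begin{proof}
Fix a large $\theta$ and some $a\in H_\theta$. Take $X\prec H_\theta$ of size $\kappa$ that includes $V_{\omega_2}\cup\{a,\Sigma,B\}$. Let $\Pi$ and $\bar B$ be the images of $\Sigma$ and $B$ under the transitive collapse $X\to\bar X$. Let $e$ be the inverse of the collapse on nodes.

The collapse fixes all the iterations, and genericity for them over $\bar X$ is the same as genericity over $V$. By induction on the nodes and $\Sigma^1_1$ absoluteness, $\bar X$ computes correctly the patterns and promises of $\Pi$, and their satisfiability. So $\Pi$ is a system, and $e$ preserves and reflects promises, satisfiability over a filter, and density. Hence $e$ is an embedding, and $\Pi$ is good. Also $B\subseteq X$, so $\B_{\bar B}=\B_B$.

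Let $M$ be any model containing these objects. Choose successor nodes $\lambda_n\in\bar B\cap M$ as in lemma~\ref{scheme}. They make $\Pi$ a plan. Put $e_n=e\res\lambda_n$, which is an embedding into the closed system $\Sigma\res e(\lambda_n)$. Then $e_{n+1}$ is a continuation of $e_n$ beyond that system.

We claim that $e_0$ is alive in $\Sigma\res e(\lambda_0)$. If not, then by closedness it is $\rho_0$-dead there for some $\rho_0$. It follows that $e_1$ is $\rho_1$-dead in an extension of $\Sigma\res e(\lambda_1)$, for some $\rho_1<\rho_0$. By closedness, it is $\rho_1$-dead in $\Sigma\res e(\lambda_1)$ itself. Continuing, we get an infinite descending sequence of ordinals, which proves the claim.

Starting from $e_0$, build an $\omega$-chain of extensions of $\Sigma\res e(\lambda_0)$. At each step, add an alive continuation, beyond the current system, of one of the embeddings obtained so far. Return to each embedding infinitely often. The union $\Sigma^*$ is good by lemma~\ref{union}. So the hypothesis of lemma~\ref{scheme} holds for $\Pi$, $\bar B$ and $M$.

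Apply that lemma with $r\ge1$. By condition (ii) of lemma~\ref{crit}, the class $\LL^+(0)$ is nonempty. For any $w\in\B_B\cap M$, the approximations from the proof of lemma~\ref{extlim} give an $M$-generic $g\ni w$ whose restrictions are variants of the components of $t$. This uses lemma~\ref{hom} only at the nodes of the branch. By lemma~\ref{crit}, $g$ has a nonzero lower bound. Since $M$ was arbitrary, $\B_B$ is distributive.

Now lemma~\ref{extlim} extends $t$ to a realization of $\Pi^\frown\bar B$ over $M$. By lemma~\ref{crit}, it gives the root rank at least $r$.

Finally, take $M$ to contain $X$ and $a$, and put $N=M\cap X$. Then $a\in N\prec H_\theta$ and $N\cap V_{\omega_2}=M\cap V_{\omega_2}$. The collapse matches the nodes of $\Sigma^\frown B$ in $N$ with the nodes of $\Pi^\frown\bar B$ in $M$. The absoluteness argument above applies to these two systems as well. So our realizations are also realizations of $\Sigma^\frown B$ over $N$, with the same ranks. Thus $\Sigma^\frown B$ is good.
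\end{proof}

\section{Model of $\ch$}\label{s-model}

We use Baumgartner's theorem \citep[Theorem~16.30]{Jech} in the following form. Suppose that an iteration of length $\omega_2$ takes direct limits at $\omega_2$ and at stationarily many smaller ordinals. If all of its proper initial segments have the $\aleph_2$-cc, then so does the whole iteration.

\begin{proof}[Proof of theorem~\ref{main}]
We build an increasing chain of good systems $\Sigma_i$ $(i<\omega_2)$. The last node $b_i$ of $\Sigma_i$ will have ancestors $\{b_j:j<i\}$.

Let $\Sigma_0$ consist of the root. Given $\Sigma_i$, pass to a closed extension by lemma~\ref{closed}. Then add a successor node $b_{i+1}$ with $b_{i+1}^-=b_i$, by corollary~\ref{addsucc}. At a limit $i$, the union of the earlier systems is good by lemma~\ref{union}. The branch $\{b_j:j<i\}$ satisfies the hypothesis of lemma~\ref{addlimit}, so we may add its limit as the node $b_i$.

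The algebras $P_i=\B_{b_i}$ form a club iteration. Let $P$ be their direct limit. Each $P_i$ is distributive by lemma~\ref{goodfacts}(c), and has the $\aleph_2$-cc by lemma~\ref{cc}. Hence $P$ has the $\aleph_2$-cc. By counting names, $|P_i|\le2^{\aleph_1}$ for all $i$, and so $|P|\le2^{\aleph_1}$.

Let $G\subseteq P$ be generic. By the chain condition, every sequence of ordinals of length at most $\omega_1$ in $V[G]$ lies in some $V[G\res i]$. Thus $P$ is distributive, and $\ch$ holds in $V[G]$.

Let $\K=(\K_\delta)$ be a sequence of dense families in $V[G]$. By $\ch$ it is coded by a subset of $\omega_1$, so it lies in some $V[G\res i]$. Its members are dense there too, because the two models have the same reals. Hence $\Phi(\K)$ is a basic family for the $i$th iterand. By density, the generic filter for that iterand contains a condition $(x,\Phi)$ with $\Phi\subseteq\Phi(\K)$. If $E$ is the club added at that stage, then every segment of $E\setminus x$ lies in $\Phi(\K)$. So the club $E\setminus x$ witnesses $\Md$ for $\K$.
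\end{proof}

\end{document}
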